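\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,enumerate,fullpage}
\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{conjecture}[theorem]{Conjecture}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\eps}{\varepsilon}
\newcommand{\boldhead}[1]{\bigskip\noindent{\bfseries #1}\par\nopagebreak\noindent}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\PSL}{PSL}
\DeclareMathOperator{\Diff}{Diff}
\DeclareMathOperator{\Homeo}{Homeo}
\DeclareMathOperator{\Per}{Per}
\DeclareMathOperator{\Stab}{Stab}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\id}{id}

\title{Deformation classes of smooth surface group actions on the circle}
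\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine the components of the space of $C^\infty$ actions of a closed surface group on the circle with nonzero Euler number. Every such action is either smoothly conjugate to a finite cover of a Fuchsian action, or can be deformed through smooth actions into $\PSL(2,\R)$. Consequently the lower bounds of Bowden and Mann on the number of components are sharp, and Mann's conjecture that rigid smooth actions are geometric holds for nonzero Euler number. We do not assume that the action is faithful, minimal or generic.

The proof first deforms the suspension foliation until it contains a family of genus two surfaces without holonomy that meets every leaf. This family is then used to correct the errors made by combinatorial deformations.
\end{abstract}

\section{Introduction}

Fix a closed oriented surface $\Sigma$ of genus $g\ge2$, with fundamental group $\Gamma$. Write $\cR_e$ for the space of homomorphisms $\Gamma\to\Diff^\infty_+(S^1)$ with Euler number $e$, in the $C^\infty$ topology. Its points describe smooth foliations transverse to the fibers of the circle bundle over $\Sigma$ with Euler number $e$. By the Milnor--Wood inequality it is nonempty exactly when $|e|\le 2g-2$. We ask when two such actions can be deformed into one another.

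\boldhead{Known results}
Let $\PSL^{(k)}$ be the $k$-fold cover of $\PSL(2,\R)$, acting on the $k$-fold cover of the circle. A representation into $\PSL^{(k)}$ is \emph{geometric} if its projection to $\PSL(2,\R)$ is discrete and faithful. Its Euler number is then $\pm(2g-2)/k$.

\begin{theorem}[Goldman \cite{Go}]\label{goldman}
For $|e|\le 2g-2$, the representations $\Gamma\to\PSL(2,\R)$ with Euler number $e$ form a nonempty path connected set. If $k|e|=2g-2$, the geometric representations into $\PSL^{(k)}$ with Euler number $e$ form $k^{2g}$ path components, distinguished by the rotation numbers of the generators.
\end{theorem}

\begin{theorem}[Matsumoto \cite{Mts}, Mann \cite{Ma}]\label{mann}
An action with Euler number $\pm(2g-2)$ is semi-conjugate to a geometric one. The connected component of a geometric representation in $\Hom(\Gamma,\Homeo_+(S^1))$ is its semi-conjugacy class.
\end{theorem}

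Thus $\cR_e$ has at least $k^{2g}+1$ components when $k|e|=2g-2$ and $k\geq2$. For path components this was first shown by Bowden \cite{Bo}. Ghys \cite{Gh1} proved that smooth actions with $|e|=2g-2$ are smoothly conjugate to Fuchsian ones. Mann asked whether the number of components is finite \cite{Ma2}. She also conjectured, both for homeomorphisms and for diffeomorphisms, that an action whose component is a single semi-conjugacy class is semi-conjugate to a geometric one \cite[Section 8 of the 2013 version]{Ma}.

Mann and Wolff \cite{MW} proved that isolated semi-conjugacy classes of actions by homeomorphisms are geometric. Their deformations come from centralizers of simple closed curves, which are usually discrete for diffeomorphisms. Larcanch\'e \cite{La} and Eynard-Bontemps \cite{Ey} construct paths of smooth foliations, but these pass through Reeb components and so do not give paths of actions.

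\boldhead{Results}
We show that the geometric representations are the only exceptions to Goldman's classification.

\begin{theorem}[\textbf{Classification}]\label{main}
Let $e\ne0$. Every $\rho\in\cR_e$ is either $C^\infty$ conjugate to a geometric representation, or joined by a path in $\cR_e$ to a representation into $\PSL(2,\R)$.
\end{theorem}

\begin{corollary}[\textbf{Number of components}]\label{count}
Let $0<|e|\le 2g-2$. The connected components of $\cR_e$ are path connected. There are $k^{2g}+1$ of them if $k|e|=2g-2$ for an integer $k\ge2$, and there is one otherwise.
\end{corollary}

\begin{corollary}[\textbf{Rigid implies geometric}]\label{rigid}
Let $e\neq 0$. If the path component of $\rho$ in $\cR_e$ lies in one semi-conjugacy class, then $\rho$ is $C^\infty$ conjugate to a geometric representation.
\end{corollary}

We do not treat Euler number zero; see Section \ref{last}.

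\boldhead{Outline}
Section \ref{background} recalls some dynamics and describes the cutting operations that we use. Section \ref{strategy} divides the proof into two propositions. Section \ref{absorb} contains the analytic tools. The two propositions are proved in Sections \ref{create} and \ref{deform}, which can be read independently of each other. Section \ref{proofs} deduces the results above.

\section{Background}\label{background}

An \emph{action} is an element of $\cR_e$ with $e\ne0$. Two actions are \emph{equivalent} if a path in $\cR_e$ joins them. We identify elements of $\Gamma$ with their images, and write $[u,v]=uvu^{-1}v^{-1}$ and $Nf=f''/f'$. The symbols $\lesssim$ and $\asymp$ denote inequality and equality up to a constant factor. We write $O(\tau^\infty)$ for a quantity whose $C^r$ norm is $O(\tau^n)$ for all $r$ and $n$. A germ is \emph{flat} if it has the Taylor series of the identity.

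\subsection{Dynamics}

Let $M\to\Sigma$ be the foliated circle bundle of an action. Fix standard generators of $\Gamma$. The leaf through $x$ is tiled by polygons whose $1$-skeleton is the Schreier graph of the orbit $\Gamma x$, and its fundamental group is $\Stab(x)$.

We use the following standard facts; see \cite{Na}. Since $e\neq0$, there is no invariant probability measure. Hence there is a unique minimal set $K$, which is the circle or a Cantor set and lies in the closure of every orbit. We also write $K$ for the corresponding union of leaves. Every end of a leaf accumulates on all of $K$. Some element has a hyperbolic fixed point in $K$ \cite{Sa,DKN}. A hyperbolic fixed point has a smooth linearizing chart on its basin, depending continuously on parameters. The leaves without holonomy form a residual set \cite{EMT}.

\subsection{Boxes and holes}

A \emph{box} is an embedded copy of $S\times I$ in $M$, where $S$ is a compact surface immersed in $\Sigma$ and the intervals $\{\mathrm{pt}\}\times I$ lie in fibers. It is \emph{trivial} if its levels $S\times\{y\}$ lie in leaves.

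Let $\alpha\times I$ be an embedded rectangle whose horizontal arcs lie in leaves and whose vertical arcs lie in fibers. Cut along it and reglue by $\varphi\in\Diff_c(I)$. The new bundle is foliated outside two vertical arcs over the ends of $\alpha$, and the holonomies around these arcs are $\varphi^{\pm1}$. In the spirit of Thurston \cite{Th}, we call them \emph{holes}, and we name a hole by its holonomy. If $\alpha$ is a closed curve with trivial holonomy, no hole appears. Such cuts give the following operations.
\begin{enumerate}[i)]
\item A hole can be conjugated in $\Diff_c(I)$. A hole $\psi_1\psi_2$ can be split into holes $\psi_1$ and $\psi_2$, and conversely. A hole $\id$ can be erased.
\item A hole can be \emph{slid} along a path in a leaf. This conjugates it by the holonomy of the path, and changes the bundle only along the band swept out by its support.
\item A hole $[u,f]^{\pm1}$ can be \emph{cancelled} by cutting with $u^{\pm1}$ along a loop with holonomy $f$.
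\end{enumerate}
All of these depend continuously on the diffeomorphisms involved, and do nothing when these are the identity. So a continuous family of cuts, in which all holes are removed in the end, gives a path of actions. Note that $\Diff_c(I)$ is convex.

\section{Proof strategy for Theorem \ref{main}}\label{strategy}

\begin{definition}
A \emph{reservoir} is a trivial box $S\times I$ whose interior meets $K$, where $S$ has genus two and one boundary component. An action is \emph{flexible} if it has a reservoir.
\end{definition}

A reservoir meets every leaf. It can be replaced by an arbitrarily thin sub-box around any of its uncountably many levels in $K$.

Point stabilizers of geometric representations are cyclic, whereas the group $\pi_1(S)$ of a reservoir fixes a point. By Theorem \ref{mann}, a flexible action therefore has $|e|<2g-2$ and is not equivalent to a geometric one. We prove two statements.

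\begin{proposition}[\textbf{Creating a reservoir}]\label{A}
An action $\rho$ that is not $C^\infty$ conjugate to a geometric representation is equivalent to a flexible action $\rho'$.

If $\rho$ is minimal and $\rho(b)$ is Morse--Smale for some given $b\in\Gamma$, then $\rho'$ can be chosen uniformly close to $\rho$, with $\rho'(b)$ Morse--Smale and having the same number of periodic points.
\end{proposition}

\begin{proposition}[\textbf{Using a reservoir}]\label{B}
Every flexible action is equivalent to a representation into $\PSL(2,\R)$.
\end{proposition}

Here \emph{Morse--Smale} means that there are periodic points and that all of them are hyperbolic.

A reservoir can absorb any hole with small support, however large its derivatives are. This lets us imitate deformations by homeomorphisms. The difficulty in Proposition \ref{A} is that the first deformation must be made without a reservoir. The difficulty in Proposition \ref{B} is that a long deformation destroys the reservoir, so new ones must be produced along the way.

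\section{Absorbing holes}\label{absorb}

The first lemma combines Mather's rolling argument \cite{Mat} with the Nash--Moser theorem. See \cite{EM} for related local perfectness results.

\begin{lemma}\label{NM}
Let $0<\lambda<1$ and let $\eta>0$ be small enough. There is $r$ with the following property. Let $a,h:[-2,2]\to\R$ be smooth and $C^r$ close to $\lambda x$ and $x+\eta$. Let $\psi$ be supported in $[-1,1]$ and $C^r$ close to $\id$. Then
\[\psi=[u,a][v,h],\]
where $u,v$ are supported in $[-1,1]$ and depend continuously on $(a,h,\psi)$. For $(a,h)$ in a bounded subset of $C^\infty$, we have $\|u-\id\|_{C^n}+\|v-\id\|_{C^n}\le C_n\|\psi-\id\|_{C^{n+r}}$.
\end{lemma}

\begin{proof}
Restrict to $v$ supported in $[-\frac12,\frac12]$. After an invertible change of variables, the derivative of $(u,v)\mapsto[u,a][v,h]$ is the operator
\[L(U,V)=(U-a_*U)+(V-h_*V)\]
on vector fields, with $a$ and $h$ replaced by nearby conjugates. We apply the Nash--Moser theorem \cite[III.1.1.3]{Ha}, with $(a,h)$ as parameters and the iteration started at $u=v=\id$. It suffices to give a smooth tame right inverse of $L$ for all $(a,h)$ near the affine pair.

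For $X$ supported in $[-1,1]$, define $TX$ in four steps.
\begin{enumerate}
\item Make the integral of $X$ zero by subtracting a multiple of $\beta-a_*\beta$. Here $\beta$ is a fixed bump of integral $1$, so $\int(\beta-a_*\beta)$ is close to $1-\lambda^2$.
\item Push forward into $[-\frac14,\frac14]$ by a fixed power of $a$.
\item Decompose by a partition of unity $\chi(x/\eta-j)$, $j\in\Z$, and push the $j$th piece forward by $h^{-j}$.
\item Push forward by $a^{-m}$, where $m$ is maximal with $\lambda^{-m}\eta\le\frac14$.
\end{enumerate}
Telescoping gives $1-T=LR$ with $R$ smooth tame. So it is enough to invert $1-T$.

For the affine pair, let $X_1$ be the result of step 2. Step 3 gives $\chi(x/\eta)Z(x/\eta)$, where $Z(y)=\sum_jX_1(\eta(y+j))$. The function $Z$ is periodic with mean zero, and $|Z'''|\lesssim\eta^2\|X\|_{C^3}$. Hence $\|TX\|_{C^3}\lesssim\eta\|X\|_{C^3}$.

In general, $TX$ is a sum of $O(1/\eta)$ push-forwards by maps with derivative $\gtrsim1/\eta$. The terms of $(TX)^{(n)}$ involving $X^{(n)}$ therefore have total weight at most $\eta^{-1}(C\eta)^{n-1}$, with $C$ independent of $n$ and $\eta$. For small $\eta$ this is $O(\eta)$, uniformly in $n\ge3$. When $n=3$, the other terms converge to their affine counterparts uniformly on the unit ball of $C^3$. So, for small $\eta$ and $(a,h)$ near the affine pair, $T$ has norm at most $\frac12$ on $C^3$, and
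\[\|TX\|_{C^n}\le\tfrac12\|X\|_{C^n}+C_n\big(\|X\|_{C^{n-1}}+\|(a,h)\|_{C^{n+1}}\|X\|_{C^0}\big).\]
By induction on $n$, the series $\sum T^j$ converges in every $C^n$ with tame bounds. It is smooth tame by \cite[II.3.1.1]{Ha}.
\end{proof}

\begin{corollary}\label{fill}
A compact family of holes $\psi_s\in\Diff_c(I)$ next to a reservoir $S\times I$ can be removed, continuously in $s$, by changing the foliation in the reservoir. The change can be confined to any open interval containing their supports. If $\psi_s=\id$, it can be undone by a deformation in the reservoir.
\end{corollary}

\begin{proof}
Subdivide the linear path from $\id$ to $\psi_s$, and apply Lemma \ref{NM} with compactly supported extensions of the affine pair. This gives $\psi_s=\psi_1\cdots\psi_n$ with $\psi_i=[u_i,v_i]$, where $u_i=\id$ if $\psi_s=\id$.

We reduce to two commutators as in \cite{BIP}. Choose $F$ whose powers move an interval containing all these supports to disjoint intervals. Put
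\[u=\prod_{i=1}^nF^iu_iF^{-i},\qquad v=\prod_{i=1}^nF^iv_iF^{-i},\qquad w=\prod_{i=0}^{n-1}F^i\psi_{i+1}\cdots\psi_nF^{-i}.\]
Then $\psi_s=[w,F][u,v]$. Use these four maps as the holonomy of $S$. If $\psi_s=\id$, then $u=w=\id$, so $F$ and $v$ can be deformed to the identity.
\end{proof}

Next we describe a pair of maps that produces a reservoir. Fix an interval $J\subset(\frac14,\frac12)$ such that $J,\lambda J,\lambda^2J$ are disjoint, and let $\eta_1>0$ be very small. A \emph{standard pair} on $[-2,2]$ consists of $a(x)=\lambda x$ and a map $h$, very $C^1$ close to $x+\eta_1$, such that
\[h(x)=x+\lambda^i\theta_i\quad\text{on }\lambda^iJ\qquad(i=0,1,2),\]
where $\theta_0,\theta_1,\theta_2$ are rationally independent.

\begin{lemma}\label{standard}
Suppose that a box meets $K$ at a height in $[-2,2]$, and that free generators of its fundamental group have a standard pair as holonomies. Then $K=S^1$ and the box contains a reservoir.
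\end{lemma}

\begin{proof}
The set $K$ contains $0$. The maps $h^ja$ with $|j|\le1/\eta_1$ are contractions whose images cover a neighborhood of $0$. So $K$ contains an interval, and $K=S^1$.

Take $x$ in the middle of $J$, and consider the points $\lambda^i(x+\sum n_l\theta_l)$ with $0\le i\le2$ and $0\le n_l\le9$. With the edges given by $a$ and $h$, they form a graph in a leaf, all of whose cycles have trivial holonomy. Contracting the $a$-edges gives a $10\times10\times10$ grid. By Euler's formula, a neighborhood of this graph in the leaf has genus at least two.
\end{proof}

A \emph{barbell} is a box over a pair of pants, with an arc, the \emph{bar}, joining two boundary curves. We require that the holonomies $a,h$ of these curves, in a coordinate transported along the bar, satisfy $a(x)=\lambda x$ with $0<\lambda<1$ and $0\in K$.

\begin{lemma}\label{barbell}
Suppose that actions $\rho_n$ have barbells with $\lambda_n\to\lambda\in(0,1)$, with $h_n\to\id$ in $C^\infty[-1,1]$, and with $h_n(0)\ne0$. Then $\rho_n$ is equivalent to a flexible action for large $n$. The deformation consists of boundedly many cuts in the barbell, by maps that tend to $\id$ in $C^1$.
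\end{lemma}

\begin{proof}
Take $\eta\ll1-\lambda$ as in Lemma \ref{NM}, and then $\eta_1\ll\lambda^2\eta$. After rescaling, and inverting $h_n$ if necessary, $h_n\to x+\eta_1$ on compact sets. Choose $v_n\to\id$, supported near $J\cup\lambda_nJ\cup\lambda_n^2J$, such that $(a_n,v_nh_nv_n^{-1})$ is a standard pair. This is possible because each of the three intervals contains boundedly many fundamental domains of $h_n$.

Cut with $v_n$ along a loop parallel to the $h$-curve. A neighborhood of the two curves and the bar now carries the standard pair. There is one hole $[v_n,h_n]$, which lies in the collar of the third boundary curve. The holonomy of that curve is close to an affine contraction with fixed point $O(\eta_1)$. Slide the hole around the collar a bounded number of times, until its support lies in $[-\eta_1/\eta,\eta_1/\eta]$.

At this scale Lemma \ref{NM} applies, and the hole can be cancelled. This does not affect the heights used for the grid in Lemma \ref{standard}. Every leaf still enters the box, so the result is flexible. Using the linear path from $\id$ to $v_n$ in place of $v_n$ gives the required path of actions.
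\end{proof}

\begin{lemma}\label{birth}
Let $M_s$, $s\ge0$, be a continuous family of bundles with one hole $\psi_s$, lying in a fixed box over a pair of pants with boundary holonomies $a_s,h_s$. Suppose that
\begin{enumerate}[i)]
\item $\psi_0=\id$, and the $\psi_s$ are supported in a compact part of the basin of a hyperbolic attracting point $p_0\in K$ of $a_0$;
\item $h_0(p_0)=p_0$ and $h_0'(p_0)=1$;
\item $\tau_s=|h_s(p_s)-p_s|>0$ for $s>0$, where $p_s$ is the fixed point of $a_s$;
\item $\psi_s-\id=O(\tau_s^\infty)$.
\end{enumerate}
Then the action of $M_0$ is equivalent to a flexible one, by an arbitrarily $C^1$ small deformation.
\end{lemma}

\begin{proof}
Linearize $a_s$. Slide the hole $O(|\log\tau_s|)$ times around the $a$-curve, into $[-\tau_s/\eta,\tau_s/\eta]$. To make this continuous in $s$, pass from $m$ turns to $m+1$ turns by splitting the hole and sliding a continuously growing factor.

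After rescaling this interval to $[-1,1]$, the map $h_s$ tends to $x\pm\eta$, so Lemma \ref{NM} cancels the hole. In each $C^r$ norm we lose only a power of $\tau_s$, so all cuts are $O(\tau_s^\infty)$. We obtain a path of actions that is continuous at $s=0$. The basin of $p_s$ meets every leaf for small $s$, so $p_s$ lies in the minimal set. At scale $\sqrt{\tau_s}$, these actions satisfy the hypotheses of Lemma \ref{barbell}.
\end{proof}

\section{Proof of Proposition \ref{A}}\label{create}

Fix a hyperbolic fixed point $p\in K$ and let $L$ be its leaf. Moving $p$ in its orbit, we may choose $a\in\Stab(p)$ with multiplier $\lambda<1$ that is represented by a simple cycle in the Schreier graph. We identify the basin of $p$ with $\R$ so that $a(x)=\lambda x$.

\subsection{Flat handles and trivial annuli}

\begin{lemma}\label{handle}
Suppose that $L$ contains a one-holed torus, disjoint from the $a$-cycle, whose holonomy germs are flat. Then the action is equivalent to a flexible one.
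\end{lemma}

\begin{proof}
Cut off the two generators of the torus so that they are the identity on $[-s,s]$ and unchanged outside $[-2s,2s]$. This changes them by $O(s^\infty)$, and creates a hole $\psi_s=\id+O(s^\infty)$. Put $\tau_s=s^{n(s)}$, where $n(s)\to\infty$ slowly enough that $\psi_s-\id=O(\tau_s^\infty)$.

Compose the first generator with $x+\tau_s\chi(x/s)$, where $\chi$ is supported in $(-1,1)$ and equals $1$ near $0$. This does not change the hole. Slide the hole to a pair of pants bounded by the first generator and the $a$-cycle, and apply Lemma \ref{birth}.
\end{proof}

\begin{lemma}\label{annulus}
Let $Q\times I$ be a trivial box over an annulus. Let $Q\times\{y\}$ be an interior level in $K$, disjoint from the $a$-cycle. Suppose that each component of its complement in its leaf has noncompact closure or contains the $a$-cycle. Then the action is equivalent to a flexible one.
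\end{lemma}

\begin{proof}
Choose a thin box around the $a$-cycle. From each side of $Q\times\{y\}$ there is a path in the leaf to this box that does not cross $Q\times\{y\}$. Let $V$ be a small open interval around $y$ with endpoints outside $\Gamma p$. Choose a path in $L$ from the $a$-cycle to $Q\times V$, stopped when it first arrives. Call the side on which it arrives the right side.

Let $Y$ be a vector field on $I$ that is positive on $V$ and zero elsewhere. Cut with $\exp(sY)$ along an arc crossing $Q$. Slide each of the two holes to the $a$-cycle, then $m$ times around it, and then back into $Q\times V$. The left boundary of $Q$ now has holonomy $\exp(sY)$. The right boundary has holonomy $h_s$, which is smooth in $s$ and equals $\exp(sY)$ outside a compact subset of $V$. Moreover
\[h_s=\id+s(Y+Z)+O(s^2),\]
where $Z$ has size $O(\lambda^m)$ and is supported near the point of arrival. Fix $m$ so that $Y+Z>0$ on $V$.

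Take the formal logarithm of $h_s$ in the variable $s$ and apply Borel's lemma. We get a smooth family $Y_s$ of fields, positive on $V$ and equal to $Y$ outside a compact subset of $V$, with $h_s=\exp(sY_s)+O(s^\infty)$. Let $\varphi_s$ be the diffeomorphism of $V$ that carries $Y$ to $Y_s$ and is the identity near the lower endpoint. Near the upper endpoint it belongs to the flow of $Y$. So it extends smoothly by the identity.

Replace the foliation inside $Q\times I$, with its two holes, by a gluing of the two sides by $\varphi_s$. There remains one hole, which is $\id+O(s^\infty)$. At $s=0$ we have the original action reglued by $\varphi_0$, and this is equivalent to the original action. The regluing leaves $p$ in the minimal set, since every leaf still reaches $Q\times V$ and then the basin of $p$.

Slide the remaining hole to the $a$-cycle. Lemma \ref{birth} now applies to the $a$-cycle and the right boundary of $Q$, with $\tau_s\asymp s$.
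\end{proof}

\begin{corollary}\label{trivialgerm}
If the action is minimal and a nontrivial element of $\Gamma$ is the identity on an interval, then the action is equivalent to a flexible one.
\end{corollary}

\begin{proof}
Some leaf without holonomy contains an essential simple closed curve. If neither side of this curve is compact, apply Lemma \ref{annulus}. Otherwise we get a trivial box of positive genus. The leaf passes through this box infinitely often, so it contains a subsurface of genus two, and this gives a reservoir.
\end{proof}

\subsection{A discreteness condition}

Regard $\gamma\in\Gamma$ as a map from the basin $\R$ to the circle. Let $w(\gamma)$ be the largest $w$ such that $|N\gamma|\le1/w$ on $[-w,w]$. Define
\[\sigma(\gamma)=\gamma'(0)w(\gamma),\qquad \sigma(y)=\sup\{\sigma(\gamma):\gamma p=y\}\quad\text{for }y\in\Gamma p.\]
Thus $\sigma(\gamma)\asymp|\gamma[-w,w]|\le1$, and $\sigma(\gamma a)=\sigma(\gamma)$. For a generator $s$, the chain rule gives $|1/w(s\gamma)-1/w(\gamma)|\lesssim\gamma'(0)$. Hence
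\begin{equation}\label{lip}
|\log w(s\gamma)-\log w(\gamma)|\lesssim\sigma(\gamma),\qquad\sigma(s\gamma)\asymp\sigma(\gamma).
\end{equation}
Similarly, if $f\in\Gamma$ satisfies $|Nf|\le1/r$ on the $r$-neighborhood of $y$, then
\begin{equation}\label{push}
\sigma(fy)\gtrsim f'(y)\min(\sigma(y),r).
\end{equation}
Consider the following condition.
\begin{itemize}
\item[(D)] The number of points $y\in\Gamma p$ with $\sigma(y)\ge r$ in an interval of length $r$ is bounded, independently of $r$ and of the interval.
\end{itemize}

\begin{lemma}\label{translations}
Suppose that (D) fails. Then there are arbitrarily small nonzero translations of $\R$ that are limits of elements of $\Gamma$, in $C^2$ on compact sets. The action is minimal, and every interval $V$ contains a point at distance $O(\log(2/|V|))$ from $p$ in the Schreier graph.
\end{lemma}

\begin{proof}
Take many points $\gamma_ip$ with $\sigma(\gamma_i)\gtrsim r$ in an interval of length $r$. Multiplying on the right by powers of $a$, arrange that $\gamma_i'(0)\asymp r$. By the pigeonhole principle we obtain elements $\theta=\gamma_j^{-1}\gamma_i$, with $N\theta$ bounded on a fixed neighborhood of $0$, such that $\theta'(0)\to1$ and $0\ne\theta(0)\to0$. Suitable conjugates $a^{-m}\theta a^m$ converge to the required translations.

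If $h$ is close to a small translation, the contractions $h^ja$ cover a neighborhood of $0$. This gives the remaining assertions.
\end{proof}

\subsection{The discrete case}

\begin{lemma}\label{cantor}
If $K$ is a Cantor set, the action is equivalent to a flexible one.
\end{lemma}

\begin{proof}
We start with a form of Hector's lemma. If $f\in\Stab(p)$ has multiplier $\mu$, then $a^{-m}fa^m\to\mu x$, so $K\cap\R$ is invariant under $x\mapsto\mu x$. The group of multipliers is therefore cyclic. If $\mu=1$, then $a^{-m}fa^m$ fixes the endpoints of a given gap for all large $m$. So $f$ has fixed points accumulating at $p$, and is flat.

If $L$ has infinite genus, choose a genus two subsurface disjoint from the $a$-cycle. A homomorphism from its fundamental group to $\Z$ vanishes on some one-holed torus, and Lemma \ref{handle} applies.

Suppose that $L$ has finite genus. By Lemma \ref{translations}, (D) holds. For each $y\in\Gamma p$ there is a gap of length $\asymp\sigma(y)$ within distance $O(\sigma(y))$ of $y$. By (D), each gap is used by boundedly many $y$. Therefore
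\[\sum_{y\in\Gamma p}\sigma(y)<\infty.\]
Remove from $L$ a neighborhood of a large finite connected subgraph that carries all the genus and contains the $a$-cycle. Let $\Omega$ be a noncompact component of the rest. It is planar, it has one boundary curve, and the sum of $\sigma$ over its vertices is as small as we like. We claim that $\partial\Omega$ has trivial holonomy. Lemma \ref{annulus} then finishes the proof.

Choose $\gamma_0$ with $\gamma_0p\in\partial\Omega$ and $w(\gamma_0)\asymp1$. We consider only edge paths in $\Omega$ that visit each vertex at most $4g$ times. By \eqref{lip}, every $\gamma$ obtained from $\gamma_0$ along such a path has $w(\gamma)\asymp1$.

Let $\ell$ be such a cycle based at $\gamma p$, and let $m$ be the sum of $\sigma$ along it. The chain rule shows that $\log\ell'$ varies by $O(m)$ on $\gamma W$, where $W$ is a fixed neighborhood of $0$. If $\mu$ is the multiplier of $\ell$, then \eqref{lip} gives
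\[1\gtrsim\sigma(\ell^j\gamma)\ge\mu^je^{-O(m)|j|}\sigma(\gamma)\qquad(j\in\Z).\]
Hence $\log\mu=O(m)$. It follows that $\gamma^{-1}\ell\gamma$ moves each $x$ in a fixed neighborhood of $0$ by $O(m|x|)$.

Since $\Omega$ is planar, $\partial\Omega$ is a product of conjugates of boundary cycles that lie arbitrarily far out in $\Omega$. The sum of the numbers $m$ for these cycles tends to zero. This proves the claim.
\end{proof}

For minimal actions we need a different argument to deal with flat germs. It uses an expansion mechanism in the style of Duminy; see \cite{Na}.

\begin{lemma}\label{tubes}
Suppose that the action is minimal and satisfies (D). For $f\in\Gamma$, the components of the complement of the fixed set of $f$ cannot be arbitrarily short.
\end{lemma}

\begin{proof}
Call an open interval $V$ a \emph{$\delta$-tube} if some $f\in\Gamma$ preserves it, has no fixed point in it, and satisfies
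\[|f'(x)-1|\le\delta,\qquad|N(f^n)(x)|\,d(x)\le\delta\qquad(x\in V,\ n\in\Z),\]
where $d(x)=|f(x)-x|$. Then $d(x)\le\delta\dist(x,\partial V)$ and $(f^n)'(x)d(x)\asymp d(f^nx)$. By the usual distortion estimate, a short component $V$ for a fixed $f$ is an $O(|V|)$-tube. We show that there is no $\delta$-tube for small $\delta$.

\emph{Step 1: $\sigma(y)\lesssim d(y)$ for $y\in V\cap\Gamma p$.} Otherwise, by \eqref{push}, a long segment of the $f$-orbit of $y$ violates (D).

\emph{Step 2: if two distinct $\delta$-tubes meet, one contains the other and is at least twice as long.} Suppose that an endpoint $z$ of the tube $(V_1,f_1)$ lies in $(V,f)$. Replacing $f$ by its inverse if necessary, assume that $x=f^{-1}z$ lies on the same side of $z$ as $V_1$. It suffices to show that $x\notin V_1$.

Suppose that $x\in V_1$. Then $d_1(x)\le\delta d(x)$. Let $\mu$ be the supremum of $\sigma/d_1$ on $V_1\cap\Gamma p$, which is finite by Step 1. Using powers of $f_1$ and \eqref{push}, find $y\in\Gamma p$ within $2d_1(x)$ of $x$, on the side away from $z$, with $\sigma(y)\gtrsim\mu d_1(x)$. Then $fy\in V_1$ lies within $3d_1(x)$ of $z$, so $d_1(fy)\le3\delta d_1(x)$. On the other hand $\sigma(fy)\gtrsim\mu d_1(x)$ by \eqref{push}. This gives $\mu\gtrsim\mu/\delta$, which is impossible.

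\emph{Step 3: transport of tubes.} Let $V_0=V,V_1,\dots,V_n=\gamma V$ be the images of a $\delta$-tube along a word, and suppose that $\sum_{i<n}|V_i|^2\le2$. We claim that $\gamma V$ is a $C\delta$-tube, with $C$ independent of the word. The quantity
\[\Delta(\gamma;x,y)=\log\frac{(\gamma y-\gamma x)^2}{(y-x)^2\gamma'(x)\gamma'(y)}\]
is additive under composition. For a generator it is $O(|x-y|^2)$, with derivative $O(|x-y|)$. Summing along the word, with one or both points at the ends of $V$, gives the Koebe estimates
\[\gamma'(x)\asymp\frac{\dist(\gamma x,\partial\gamma V)}{\dist(x,\partial V)},\qquad|N\gamma(x)|\lesssim\frac1{\dist(x,\partial V)}.\]
In particular $|N\gamma|\,d\lesssim\delta$. The claim follows from the chain rule for $\gamma f^n\gamma^{-1}$.

Now take a shortest word with $p\in\gamma V$. The intervals $V_i$ are distinct. Inductively they are all $C\delta$-tubes, because Step 2 applied to $V_0,\dots,V_{n-1}$ gives $\sum_{i<n}|V_i|^2\le\sum_{j\geq0}2^{-j}$. Step 1 then gives $\sigma(p)\lesssim\delta$, which is false for small $\delta$.
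\end{proof}

The idea of obtaining an invariant projective structure from summability of the Schwarzian derivative comes from \cite{FK,A+}. Deroin \cite{De} treats expanding analytic groups.

\begin{lemma}\label{geometric}
Suppose that the action is minimal and satisfies (D), and that no nontrivial element of $\Gamma$ is the identity on an interval. Then it is $C^\infty$ conjugate to a geometric representation.
\end{lemma}

\begin{proof}
Suppose that $1\ne f\in\Stab(p)$ has multiplier $1$. By Lemma \ref{tubes}, $f$ has no fixed point just to the right of $p$. Fix a positive $y\in\Gamma p\cap\R$. For fixed $n$ and large $m$, the points $f^ja^my$ with $0\le j\le n$ are distinct. They lie within $o(\lambda^m)$ of each other and have $\sigma\gtrsim\lambda^m$. This contradicts (D). So $\Stab(p)$ is abelian, hence equal to $\langle a\rangle$, and $L$ is a cylinder.

For small $r$, take the component of the subgraph $\{\sigma\ge r\}$ that contains the $a$-cycle. By (D) it has $O(1/r)$ vertices. Let $z_r$ be its boundary cycle facing either end of $L$. By \eqref{lip}, $\sigma\asymp r$ on $z_r$. Lift $z_r$ to a path $\gamma_0,\dots,\gamma_n=\gamma_0a$ in $\Gamma$. Since $\sum\sigma(\gamma_i)=O(1)$, all $w(\gamma_i)$ are comparable.

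Write $\mathcal S(\gamma)$ for the Schwarzian derivative at $0$. Then $\mathcal S(\gamma_0a)=\lambda^2\mathcal S(\gamma_0)$ and $|\mathcal S(\gamma_{i+1})-\mathcal S(\gamma_i)|\lesssim\gamma_i'(0)^2$. Summing, we get
\begin{equation}\label{schw}
|\mathcal S(\gamma)|\,w(\gamma)^2\lesssim r\qquad\text{whenever }\gamma p\in z_r.
\end{equation}
Let $\gamma p\ne p$ lie in the basin. The numbers $w(a^m\gamma)$ are bounded below, and $\mathcal S(a^m\gamma)$ converges to the Schwarzian derivative at $0$ of $\gamma$ written in the linearizing chart. The path through the points $a^m\gamma p$ goes to infinity in $L$, so it crosses a cycle $z_r$ for every small $r$. By \eqref{schw}, the limit is zero.

By the chain rule and the density of $\Gamma p$, every element of $\Gamma$ is projective in the linearizing chart. So $\Gamma$ preserves a projective structure on the circle. The holonomy of this structure is central, since otherwise its automorphism group would be virtually abelian and would preserve a measure. Thus the action is smoothly conjugate into some $\PSL^{(k)}$. It is faithful by assumption. It is not dense, by (D), and is therefore discrete.
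\end{proof}

\subsection{The non-discrete case}

Assume now that (D) fails and that no nontrivial element is the identity on an interval. The elements given by Lemma \ref{translations} need not be carried by embedded boxes. We use the following criterion to find some that are.

\begin{lemma}\label{bar}
There is an integer $\nu$ with the following property. Suppose that we have a sequence of words $f$ of length $n$ with prefixes $\omega_0=1,\dots,\omega_n=f$, of intervals $V$ with $|V|\to0$, and of numbers $\kappa\le|V|^\nu$ and $\Lambda\geq1$. Suppose that $n,\Lambda\le1/|V|$, and that on $V$
\begin{enumerate}[i)]
\item $\omega_j'\ge1/\Lambda$ and $|\omega_j^{(r)}|\le C_r\Lambda^r$ for every $r$;
\item $\dist(\omega_i,\omega_j)\ge\kappa$ for $0\le i<j<n$;
\item $|f-\id|=o(\kappa/\Lambda)$, and $f$ fixes no point of $\Gamma p$.
\end{enumerate}
Then the action has a sequence of barbells as in Lemma \ref{barbell}.
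\end{lemma}

\begin{proof}
Pass to a subinterval of length $|V|^3$ whose images under the $\omega_j$ stay at distance $|V|^4$ from the vertices of the $a$-cycle. For $\frac14\le\theta\le\frac12$, let $V_\theta$ be the middle part of this subinterval of relative length $\theta$. Let $\ell(\theta)$ be the distance in the Schreier graph from the $a$-cycle to $\bigcup_{j<n}\omega_jV_\theta$.

By Lemma \ref{translations}, $\ell(\theta)=O(|\log|V||)$. So $\ell$ is constant on an interval $[\theta_1,\theta_2]$ of length $\gtrsim1/|\log|V||$. Take a shortest path for $\theta_1$, ending at $\omega_jy$ with $y\in V_{\theta_1}$. All derivatives along it lie between $|V|^C$ and $|V|^{-C}$, where $C$ does not depend on $\nu$.

We claim that the interior vertices of this path are at distance at least $\sqrt\kappa$ from each other, from the $a$-cycle, and from all the points $\omega_iy$. Otherwise we could skip part of the path, and move its endpoint by at most $\sqrt\kappa\,|V|^{-C}$. For large $\nu$ this would give $\ell(\theta_2)<\ell(\theta_1)$.

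Transport the interval of radius $\kappa/(10C_1\Lambda)$ about $y$ along $f$, along the path, and around the $a$-cycle. The resulting intervals at the vertices are disjoint, so we get an embedded barbell. After rescaling, the holonomy of $f$ tends to $\id$ in $C^\infty$ by i) and iii). It moves the fixed point of $a$, because $fy\ne y$.
\end{proof}

\begin{lemma}\label{nondiscrete}
Under the present assumptions, the hypotheses of Lemma \ref{bar} can be satisfied.
\end{lemma}

\begin{proof}
\emph{Case 1: $\Stab(p)$ is not cyclic.} Then it contains a nonabelian free group. The group of $\nu$-jets at $p$ is solvable, so some nontrivial element has trivial $\nu$-jet. The graph of $\nu$-jets at $p$ of elements of $\Gamma$ thus contains a simple cycle that is nontrivial in $\Gamma$. This gives a word $f$, with trivial $\nu$-jet at a point $p'$, whose proper prefixes have distinct $\nu$-jets at $p'$. On $p'+[x,2x]$ these prefixes are $\gtrsim x^\nu$ apart, and $|f-\id|\lesssim x^{\nu+1}$.

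If $f$ is not flat, take $V=p'+[x,2x]$ and $\kappa\asymp x^\nu$, with $x\to0$. If $f$ is flat, let $d=O(x^\infty)$ be its maximal displacement on this interval; it is positive. Interpolation gives $|f'-1|\lesssim d^{1-1/(4\nu)}$ there. So $f$ has no fixed point on a subinterval $V$ of length $d^{1/(2\nu)}$, and we take $\kappa=\sqrt d$.

\emph{Case 2: $\Stab(p)=\langle a\rangle$.} We use the iterated commutators of Ghys \cite{Gh2}. Let $\alpha_0$ be close to a very small translation and put $\beta_0=a^{-1}\alpha_0a$. These do not commute in $\Gamma$. Otherwise, since maximal cyclic subgroups are malnormal, $\alpha_0$ would commute with $a$ and fix $p$. Put
\[\alpha_{i+1}=[\alpha_i,\beta_i],\qquad\beta_{i+1}=[\alpha_i^{-1},\beta_i^{-1}].\]
These elements are nontrivial. Let $\eps_i$ be their $C^0$ distance from $\id$ near $0$. Their $C^r$ distances from $\id$ grow at most exponentially, and interpolation between $C^0$ and $C^2$ gives $\eps_{i+1}\le C^{i+1}\eps_i^{3/2}$. Hence $\eps_i\le\exp(-(5/4)^i)$ on a fixed interval $W$, and the distances in every $C^r$ are summable. In particular, the prefixes of all the words $\alpha_m$, and their inverses, are bounded in $C^\infty$ on $W$ and its images.

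Start with $f=\alpha_m$, which has length $O(4^m)$. Put $\eps=\exp(-(5/4)^m)$ and $\mu=e^{m^2}$, and take $V\subset W$ of length $\eps^{1/(2\nu)}$. We shorten $f$, updating $\eps$ and $V$ so that $|f-\id|\le\eps$ on $V$.

Suppose that two proper prefixes satisfy $\sup_V\dist(\omega_i,\omega_j)\le\mu\eps$, with $i<j$. Then $f$ splits into two words: the part between $i$ and $j$, considered on $\omega_iV$, and the word obtained by deleting that part. Both are within $\mu^2\eps$ of the identity. If the shorter word is nontrivial in $\Gamma$, pass to it and multiply $\eps$ by $\mu^2$. This happens $O(m)$ times, since it halves the length. If the shorter word is trivial, pass to the longer one. A succession of steps of this second kind only conjugates $f$ by one prefix.

At every stage, each prefix is equal in $\Gamma$ to a product of $O(m)$ subwords of $\alpha_m$. So i) holds with $\Lambda=e^{O(m)}$. When the process stops, $\eps$ and $|V|$ have changed by factors $e^{O(m^3)}$, and any two proper prefixes differ by more than $\mu\eps$ somewhere on $V$.

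Each difference $\omega_j-\omega_i$ is within $\eps$ of a polynomial of degree $4\nu$ on $V$. There are $e^{O(m)}$ of these polynomials. Pass to a subinterval of relative length $e^{-O(m)}$ that is at relative distance $e^{-O(m)}$ from all their roots. On it, ii) holds with $\kappa=\mu\eps e^{-O(m)}$. We have $\kappa\le|V|^\nu$ and $\eps=o(\kappa/\Lambda)$. Finally $f'\to1$ on $V$, whereas a nontrivial element fixing a point of $\Gamma p$ has multiplier $\lambda^j$ with $j\ne0$. So iii) holds.
\end{proof}

\begin{proof}[Proof of Proposition \ref{A}]
Lemma \ref{cantor} treats non-minimal actions. Minimal actions are covered by Corollary \ref{trivialgerm}, by Lemma \ref{geometric}, or by Lemmas \ref{nondiscrete}, \ref{bar} and \ref{barbell}.

For the second assertion, note that a generator crosses a barbell from Lemma \ref{bar} boundedly often at each height, and that the coordinates of these barbells have distortion tending to zero. So all deformations used in the minimal case are $C^1$ small, except for the regluing by $\varphi_0$ in Lemma \ref{annulus}. That regluing is supported in an arbitrarily thin box around a leaf without holonomy. It is therefore uniformly small, and does not affect $b$ near its periodic orbits.
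\end{proof}

\section{Proof of Proposition \ref{B}}\label{deform}

\subsection{Morse--Smale curves}

A \emph{curve} is an element of $\Gamma$ represented by a nonseparating simple closed curve. If curves $b$ and $t$ cross once, at the base point, then $tb^n$ is again a curve.

\begin{lemma}\label{MS}
Every flexible action is equivalent to a flexible action with a Morse--Smale curve.
\end{lemma}

\begin{proof}
First we find a curve with a periodic point. If $b$ has none, then it is an irrational rotation in some continuous coordinate, by Denjoy's theorem. The curves crossing $b$ once generate $\Gamma$, so one of them, $t$, is not a rotation. Then some $tb^n$ has a fixed point. We may thus assume that $\Per(b)\ne\emptyset$.

Each periodic orbit of $b$ gives a closed curve in a leaf, which meets the reservoir in at most $n$ components, for some fixed $n$. Choose $n+1$ disjoint thin sub-reservoirs that miss one such closed curve. In each, deform the holonomy to $(a,\id,h,\id)$. Here $(a,h)$ is a compactly supported extension of the affine pair of Lemma \ref{NM}, centered at a point of $K$, and $a$ attracts the whole interior of the supports to $0$. The new minimal set meets one of these boxes, so the new action is minimal, as in Lemma \ref{standard}. The rotation number of $b$ is unchanged.

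Let $x\in\Per(b)$. Its closed curve misses one of the boxes. It is nonzero in $H_1(\Sigma)$, so neither of its sides in the leaf is compact, and both sides reach that box. Cut across the curve by a small diffeomorphism supported near $x$. Slide the two holes to the box without crossing the curve, and cancel them by Lemma \ref{NM}.

This realizes any small perturbation of the return map of $b$ on a fixed neighborhood of $x$ by a $C^\infty$ small deformation of the action. The construction remains valid for nearby actions. Cover $\Per(b)$ by finitely many such neighborhoods. Make one periodic point hyperbolic, and then apply Sard's theorem in each neighborhood in turn. The resulting action is still minimal, and $b$ is Morse--Smale. Now apply the second part of Proposition \ref{A}.
\end{proof}

As in \cite{Ma}, the relevant combinatorial information is whether certain periodic orbits alternate.

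\begin{lemma}\label{twist}
Let $b_0$ be Morse--Smale of period $q$, with $k$ attracting points $A$ and $k$ repelling points $B$. Let $Z$ be a finite set disjoint from $A\cup B$, containing $k$ points $z_1,\dots,z_k$ that do not alternate with $B$. Let $b$ be uniformly close to $b_0$. Suppose that $t$ maps $\Per(b)$ close to $Z$, and maps the periodic points near the $i$th point of $A$ close to $z_i$. Then, for large $n$, the map $tb^{qn}$ is Morse--Smale with fewer than $k$ attracting periodic points.
\end{lemma}

\begin{proof}
Let $O$ be a small neighborhood of $\Per(b)$, so that $\overline O\cap t\overline O=\emptyset$. For large $n$, the map $tb^{qn}$ sends the complement of $O$ into $tO$. So each periodic orbit lies in $tO$ or in $O$. The derivatives of $b^{\pm qn}$ tend to zero on compact sets disjoint from $\Per(b)$. Hence the orbits in $tO$ are hyperbolic attracting, and those in $O$ are hyperbolic repelling.

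The attracting periodic points lie near the $z_i$, at most one near each. Two of the $z_i$ lie in the same basin of $b_0$, so they are sent near the same $z_j$. They cannot both be near periodic points.
\end{proof}

\subsection{States}

Let $\rho$ be flexible, with a Morse--Smale curve $b$. Denote its $k$ attracting points by $A$ and its $k$ repelling points by $B$.

Choose a trivalent spine $Y$ of $\Sigma$ cut along $b$, in which one boundary curve is a loop edge $b$ at a vertex $o$. There are no other loop edges. The other boundary curve is a closed path $c$ that starts with $b$ and then traverses each other edge twice. With $H=\pi_1(Y,o)$, we have
\[\Gamma=\langle H,t\mid tbt^{-1}=c\rangle.\]
An action is described by a circle at each vertex, a diffeomorphism $f_\xi$ for each edge $\xi$, and the map $t$. Put $C_0=tA$, and let $C_1=bC_0,\ C_2,\dots$ be its images at the successive corners of $c$. Each edge other than $b$ carries two of these sets, which we call its \emph{strands}.

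Let $U$ be a small union of $k$ closed intervals around $A$, with $bU\subset\operatorname{int}U$. Then $D=U\setminus bU$ is a fundamental domain for $b$ on $S^1\setminus\Per(b)$. The \emph{pins} are the points $\partial U$ on the edge $b$, and the points obtained on the successive edges by carrying $t(\partial U)$ once around $c$.

\begin{definition}
A \emph{state} is a tuple $f=(f_\xi)$ that agrees with $\rho$ near the pins, and such that $f_b$ is Morse--Smale with attracting set $A$ and repelling set $B$.
\end{definition}

For a state, $t|_D$ extends uniquely to a smooth order preserving embedding
\[t_f:S^1\setminus\Per(b)\to S^1,\qquad t_fb=ct_f.\]
It may jump at $\Per(b)$. So a state gives a foliated bundle away from a closed singular set over $b$, and boxes make sense there. The translation numbers of $b$ and $c$ differ by $\pm e$, while $cb^{-1}$ is a product of commutators. Hence $H$ preserves no measure and has a unique minimal set. Let $K_f$ be the closure of the orbit of this set under the maps $f_\xi^{\pm1}$ and $t_f^{\pm1}$. We use $K_f$ to define reservoirs of states. An open set meets $K_f$ exactly when it meets every orbit, and this persists under uniformly small changes.

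Let $\cG_f$ be the graph whose vertices are the points of the vertex circles, and whose edges are the pairs $(x,f_\xi x)$ and the pairs $(x,tx)$ with $x\in D$. By Britton's lemma, its fundamental groups inject into $\Gamma$. A compact subsurface of a leaf, away from the singular set, is carried by a finite subgraph of $\cG_f$, and its holonomy depends only on the germs along that subgraph. The \emph{excess} of a finite graph is its number of edges minus its number of vertices. A reservoir gives many disjoint graphs of positive excess.

Call a path of states \emph{good} if, near each time, some fixed box is a reservoir of all the states.

\begin{lemma}[\textbf{Smoothing}]\label{smooth}
If a good path joins $\rho$ to a state $f$, then $\rho$ is equivalent to a flexible action whose edge maps are uniformly as close to $f$ as we like. If $c$ is Morse--Smale with $k$ attracting points for $f$, then so are $c$ and $b$ for this action. If $f$ is itself an action, then $\rho$ is equivalent to $f$.
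\end{lemma}

\begin{proof}
Along the path, replace $t_f$ by a diffeomorphism that agrees with it outside the $\eps$-neighborhood of $\Per(b)$. By convexity this can be done continuously, with no change at an endpoint that is an action. We obtain smooth bundles with one hole at each point of $\Per(b)$. Seen from the side of $b$, their supports have size $O(\eps)$.

Fix a time. The $H$-orbit of each hole meets the reservoir in infinitely many levels. A \emph{scheme} is a choice, for each hole, of a level of a reservoir and a nonsingular path in the leaf from the hole to that level. The levels must be disjoint, and the paths must not cross them. Schemes exist, because disjoint subsurfaces with connected boundary do not separate a leaf.

After thickening the levels slightly, a scheme remains valid for nearby times and all small $\eps$. It removes the holes continuously: slide them along the paths and apply Corollary \ref{fill}. Finitely many schemes cover the path of states.

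It remains to pass from one scheme to another at a fixed time. Call two schemes compatible if all their levels are disjoint and none is crossed by a path of either scheme. For compatible schemes, split each hole into two factors, one for each scheme, and vary the splitting from one extreme to the other. Any two schemes $\mathcal S_1,\mathcal S_4$ are joined by a chain $\mathcal S_1,\mathcal S_2,\mathcal S_3,\mathcal S_4$ of compatible ones. To see this, choose the levels of $\mathcal S_2$ and $\mathcal S_3$ disjoint from everything already chosen. Then choose the paths of each so as to avoid the levels of its two neighbors.

All the cuts used are uniformly $O(\eps)$ small. They miss a thin sub-reservoir chosen in advance, and they do not cross the curve $c$ near its periodic orbits. The assertions follow.
\end{proof}

Say that $\rho$ is in \emph{general position} if, at each vertex, the sets $C_j$ are disjoint from each other and from the images of $A\cup B$ along embedded paths from $o$. A generic small perturbation of the edge maps, away from a thin reservoir and from generic pins, achieves this. By Lemma \ref{smooth}, we may assume from now on that $\rho$ is in general position, without changing $k$.

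\subsection{Carrying a reservoir along a deformation}

\begin{lemma}[\textbf{Transport}]\label{transport}
Let $U$ be small and let $f'$ be a state. Assume that $k=1$ or $f'_b=\rho(b)$. Suppose that $\cG_{f'}$ contains a finite graph $E'$, avoiding $\Per(b)$, whose components have positive excess and whose total excess is at least $5$. Then a good path joins $\rho$ to a state uniformly as close to $f'$ as we like. If $f'$ is a flexible action, the path can end at $f'$.
\end{lemma}

\begin{proof}
Using the reservoir, choose a graph $E\subset\cG_\rho$ with the same properties as $E'$ and disjoint from it. Call an edge \emph{frozen} if it is a $t$-edge, lies very near a pin, or is a $b$-edge very near $\Per(b)$. By general position, the only cycles of frozen edges are the periodic orbits of $b$.

\emph{Step 1: a chain of graphs.} Given a set of edges from $E\cup E'$, we \emph{sort} it as follows. On each edge $\xi$ of $Y$, and between consecutive pins, rematch its sources and targets in increasing order. Sorting preserves the excess. Each sorted pair $(x,y)$ has $y$ between $\rho(\xi)(x)$ and $f'_\xi(x)$. Hence the sorted graph is realized by a state.

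Add the edges of $E'$ to $E$ one at a time, building each component as a connected graph. Then remove the edges of $E$ in the opposite manner. Sort at every stage. The excess is always at least $4$.

Two successive sorted graphs differ by a shift of a block of consecutive pairs. We carry out this shift by alternately deleting one pair and adding one pair, which lowers the excess by at most $2$. We obtain a chain
\[E=E_0,E_1,\dots,E_n=E'\]
of realizable graphs of positive excess, in which any two consecutive graphs are nested.

\emph{Step 2: a path of states.} Choose local coordinates at all vertices of $E\cup E'$ in which the frozen edges between them are the identity. Realize each $E_i$ by a state in which all its edges have identity germs in these coordinates. If $k>1$, keep $f_b$ uniformly close to $\rho(b)$ and equal to it near $\Per(b)$. Join consecutive states linearly. Along each segment, the smaller of the two graphs keeps trivial holonomy, and it contains a connected subgraph of rank two.

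For each segment, choose a thin box parallel to this subgraph, with all these boxes disjoint. Change the maps on two edges outside a spanning tree that contains the frozen edges, so that the box carries a standard pair. Make this change just before the segment, and undo it once the next box is ready. We call a box \emph{active} while it carries the standard pair.

The first state is uniformly close to $\rho$, and we can leave a thin sub-reservoir of $\rho$ untouched until the first box is active. The same applies at the other end if $f'$ is a flexible action. Otherwise we stop while the last box is active.

By the proof of Lemma \ref{standard}, if $K_f$ meets an active box, then $K_f$ is everything and every active box contains a reservoir. It remains to arrange that this happens at all times.

\emph{Step 3: a generic perturbation.} Make the path smooth in time. Over the times when some box is active, perturb it slightly, keeping the frozen edges and the active boxes. We claim that, for a generic perturbation, no graph of excess at least $2$ ever occurs in $\cG_f$ outside the active boxes.

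Indeed, a tree of frozen edges depends on one parameter, and a component of frozen edges containing a periodic orbit of $b$ depends on none. Each other edge imposes one equation, and these equations can be perturbed independently. Counting time as a further parameter, there are more equations than unknowns. The claim follows from the multijet transversality theorem.

\emph{Step 4: the active boxes meet $K_f$.} Suppose that $K_f$ misses them at some time. Each $f_\xi$ sends gaps of $K_f$ to gaps. A gap at $o$ either has closure disjoint from $\Per(b)$, or is $b$-periodic. In the first case $t_f$ sends it to a gap. In the second case it contains the components of $S^1\setminus\Per(b)$ that it meets, and $t_f$ sends each of them into a $c$-periodic gap.

Form the graph $\cG^*$ whose vertices are the gaps. Its edges are given by the $f_\xi$, together with one $t$-edge for each $b$-orbit of gaps of the first kind. If a component of $\cG^*$ had rank at least two, then the left endpoints and the right endpoints of the gaps would give two disjoint subgraphs of $\cG_f$ of positive excess. These lie in $K_f$, contrary to Step 3. So each component of $\cG^*$ has at most one cycle.

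Consequently, a reduced path in $\cG^*$ between $b$-periodic gaps at $o$ is a power of $b$, and one between $c$-periodic gaps is a power of $c$. No component contains gaps of both kinds. Now add to $\cG^*$ the remaining $t$-edges, which join $b$-periodic gaps to $c$-periodic gaps. Since $t^{-1}ct=b$, the closed paths at any vertex of the enlarged graph still represent a cyclic subgroup of $\Gamma$. But an active box gives closed paths at one gap that generate a free group of rank two. This is a contradiction.
\end{proof}

\subsection{Reduction to one attracting point}

Among the flexible actions equivalent to the given one, and their Morse--Smale curves, choose $(\rho,b)$ in general position with $k$ minimal.

\begin{lemma}\label{one}
We have $k=1$.
\end{lemma}

\begin{proof}
Suppose that $k\ge2$. Consider an embedded path in $Y$ from $o$ that ends with an edge $\xi$ at a vertex $v$. Let $B_\xi$ be the image of $B$ along it. There are three sets $C_j$ at $v$: the two strands of $\xi$, and the set $C^\xi$ at the opposite corner.

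The path, ending at any of the three corners, is a simple arc between the two boundary curves. So it closes up to a curve crossing $b$ once. Lemma \ref{twist} and the minimality of $k$ show that each of the three sets alternates with $B_\xi$. (The disjointness required there holds after a further small perturbation.) In the same way, $C_0$ and $C_1$ alternate with $B$ at $o$. We claim that
\begin{itemize}
\item[$(*)$] no component of the complement of the strands of $\xi$ meets both $B_\xi$ and $C^\xi$.
\end{itemize}

Otherwise there are points $x\in B_\xi$ and $y\in C^\xi$ in one component, with no other point of these two sets between them. Change $f_\xi$ in this component so that $x$ moves to $y$. Perturbing the edges other than $b$ away from the strands, we may assume that $c$ is Morse--Smale, and that this is the only coincidence at that corner between periodic points of $b$ and of $c$.

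Take seven consecutive points of a $b^q$-orbit just to the right of $x$, and seven consecutive points of a $c^q$-orbit just to the right of $y$, where $q$ is the period. Make a tiny further change of $f_\xi$ that matches these points in order and moves $x$ slightly past $y$. For small $U$, the result is a state $f'$. The graph $\cG_{f'}$ contains a ladder with seven rungs, which has excess $5$. Moreover $B_\xi$ and $C^\xi$ no longer alternate. By Lemmas \ref{transport}, \ref{smooth} and \ref{twist}, an equivalent flexible action has a Morse--Smale curve with fewer than $k$ attracting points. This proves $(*)$.

We now orient $\cG_\rho$, ignoring the countably many orbits that meet $\Per(b)$, so that every vertex has exactly one outgoing edge. Then no finite subgraph has positive excess, contradicting the existence of a reservoir.

Choose a maximal tree in $Y$. Let $v\ne o$, and let $\xi$ be the tree edge by which we reach $v$. By $(*)$, in each component of $S^1\setminus B_\xi$, the point of $C^\xi$ lies between the two strands of $\xi$. Assign each of the two arcs next to this point to the edge whose strands bound it. Assign the remaining arcs to $\xi$. At $o$, in each component of $S^1\setminus B$, assign the arc between $C_0$ and $C_1$ to the edge other than $b$.

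Every edge of $\cG_\rho$ over a tree edge is then assigned to exactly one of its ends. The same holds over any other edge $\zeta\neq b$. To see this, direct $\zeta$ from $v'$ to $v$, where $v$ is not on the tree path to $v'$. Among the $2k$ components of the complement of its strands, those assigned at $v'$ are the $k$ that miss $B_\zeta$. Those assigned at $v$ are $k$ components that miss $C^\zeta$. By $(*)$, the components that miss $C^\zeta$ are exactly the $k$ that meet $B_\zeta$.

Such an edge $\zeta$ exists, since $g\ge2$. At its endpoint $v$, the three corners occur in the same order in all $k$ components of $S^1\setminus B_\xi$, because a change of order would give one more component missing $C^\zeta$. This order is inherited along the tree. After a reflection we may therefore assume that the cyclic order at $o$ is $B,C_0,C_1$, repeated $k$ times. Since $C_1=bC_0$, the points of $A$ lie in the arcs $(C_1,B)$.

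Assign the arcs $(B,C_0)$ to $b$ and the arcs $(C_1,B)$ to $b^{-1}$. Now every vertex has one outgoing edge, and all edges except the $t$-edges are oriented.

Let $x\in D$. If $x$ is just to the right of $A$, the arrows from $x$ follow $b^{-1}$ forever. If $x$ is just to the left of $A$, then $tx$ is just to the left of $C_0$, and the arrows from $tx$ follow $c$ forever. Indeed, the first arrow is along $b$, and a point next to $C_j$ is assigned to one of the two edges at that corner, but not to the one by which it arrived. So each $t$-edge has one end at the start of a directed ray, and these rays are disjoint. Reverse each ray, and direct the $t$-edge away from its starting point. This is the required orientation.
\end{proof}

\subsection{Finishing the proof of Proposition \ref{B}}

Now $A$, $B$ and each $C_j$ are single points. For each edge $\xi\ne b$, choose a M\"obius map that agrees with $f_\xi$ on the two strands. For $b$, choose the hyperbolic map with attracting point $A$ and repelling point $B$ that sends $C_0$ to $C_1$.

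On any one edge, the ratio of the derivatives at the two strands is still arbitrary. Use this to make the multiplier of $c$ at $C_0$ equal to that of $b$ at $A$. Then $b$ and $c$ are conjugate in $\PSL(2,\R)$, and we obtain a representation $\rho_1:\Gamma\to\PSL(2,\R)$. It has Euler number $e$, because the translation numbers of $b$ and $c$ are unchanged.

The image of $\rho_1$ is dense or cocompact, since $e\ne0$, so $\rho_1$ is minimal. It is not conjugate to a geometric representation, since $|e|<2g-2$ and $\rho_1(b)$ has only two periodic points. By Proposition \ref{A}, $\rho_1$ is equivalent to a flexible action $\rho_2$ for which $b$ is Morse--Smale with $k=1$. Moreover the points $A,B,C_j$ of $\rho_2$ have the same cyclic orders as those of $\rho$.

We change coordinates for $\rho_2$ at the vertices. Near $A$, identify a small trapping interval of $\rho_2(b)$ with $U$, so that $\rho_2(b)$ agrees with $\rho(b)$ near $\partial U$. Transport this identification by $t$, and then along $c$, to neighborhoods of the $C_j$. These neighborhoods are disjoint and have the same cyclic orders for both actions. So the identifications extend to diffeomorphisms of the vertex circles that also match $B$.

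In these coordinates $\rho_2$ is a state for $\rho$, with the same map $t$ on $D$. Its reservoir provides the graph $E'$ of Lemma \ref{transport}. By that lemma and Lemma \ref{smooth}, $\rho$ is equivalent to a conjugate of $\rho_2$. Since $\Diff_+^\infty(S^1)$ is path connected, $\rho$ is equivalent to $\rho_1$. \qed

\section{Proof of Theorem \ref{main} and its corollaries}\label{proofs}

Theorem \ref{main} is the combination of Propositions \ref{A} and \ref{B}.

By Theorems \ref{main} and \ref{goldman}, $\cR_e$ is a union of the following path connected sets: the path component containing the representations into $\PSL(2,\R)$, and, if $k|e|=2g-2$ with $k\ge2$, the $k^{2g}$ families of conjugates of geometric representations.

When $|e|<2g-2$, the rotation number of some element is nonconstant on the representations into $\PSL(2,\R)$ with Euler number $e$ (\cite{Go}; see \cite[Proposition 8.3 of the 2013 version]{Ma}). So the first set is not contained in one semi-conjugacy class. This proves Corollary \ref{rigid}.

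By Theorem \ref{mann}, rotation numbers are constant on the connected component of a geometric representation. The sets listed above therefore lie in distinct connected components, even in $\Hom(\Gamma,\Homeo_+(S^1))$. This proves Corollary \ref{count}. \qed

\section{Euler number zero}\label{last}

The hypothesis $e\ne0$ rules out invariant measures for $\Gamma$ and for the subgroup $H$. When $e=0$ the foliation may have compact leaves, and then no reservoir need meet every leaf. Our arguments do not cover this case. We expect that it produces no further components.

\begin{conjecture}
The space $\cR_0$ is path connected.
\end{conjecture}

\end{document}
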